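\documentclass{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Rsc}{\calR^{\rm sc}_g}
\newcommand{\cinf}{C^\infty}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1 \Vert}
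\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\brak}[1]{\langle #1 \rangle}

\begin{document}

\title[Resonances and the convex core]{Resonance asymptotics and the volume of the convex core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weighted Weyl law for the resonances of convex cocompact hyperbolic $3$-manifolds, and of their perturbations inside the convex core. When the core has nonempty interior and no totally geodesic boundary component, the constant is given by the volume of the core minus half the length of its bending lamination. The same constant governs the growth of the Selberg zeta function at the negative integers.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the resonance set of a complete, connected Riemannian $3$-manifold $(X,g)$ with \emph{convex cocompact ends}. To explain the term, let $\Gamma\subset {\rm PSL}(2,\bbC)$ be a torsion-free, non-elementary, convex cocompact group with domain of discontinuity $\Omega\ne\emptyset$. The quotient $X_\Gamma := \Gamma\backslash\bbH^3$ has a compact convex core $K_\Gamma$ and a conformal boundary $\Sigma := \Gamma\backslash\Omega$. We require that
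\[
X = K_0 \sqcup X_0,
\]
where $K_0$ is compact and $X_0$ is isometric to $X_\Gamma - K_\Gamma$. The main example is $X_\Gamma$ itself, but the metric and the topology are unrestricted inside $K_0$.

The resolvent $(\Delta_g - s(2-s))^{-1}$ continues meromorphically to $\bbC$, by Mazzeo--Melrose \cite{MM} and Guillop\'e--Zworski \cite{GZ95}. Its poles, listed with multiplicity, form the resonance set $\calR_g$, and we write
\[
N_g(t) := \#\{\zeta\in\calR_g:\> \abs{\zeta-1}\le t\}.
\]

The bound $N_g(t) = O(t^3)$ is due to Cuevas--Vodev \cite{CV} and Borthwick \cite{B08}, and J\'ez\'equel \cite{Jez} has extended it to even asymptotically hyperbolic metrics with analytic ends. Much less is known about the constant. Upper bounds with geometric constants have been found when the ends admit a separation of variables, by Borthwick \cite{B12} for surfaces and by Borthwick--Philipp \cite{BP} for warped-product ends. In \cite{BP} the constant is twice the Weyl constant of the core plus a contribution from the ends, and there is no corresponding lower bound. The lower bounds of \cite{GZ97, Perry, B08} are derived from the singularity of the wave trace at time zero. In even dimensions they involve a renormalized volume, but in odd dimensions the method produces only the Euler characteristic. As far as we know, no asymptotic formula has connected the resonances of a general convex cocompact $3$-manifold to a volume.

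We will establish such a formula. Let $L$ be the length of the bending lamination of $\del K_\Gamma$. By \cite{EM} (see also \cite[\S2]{Mazzoli}), the surface at distance $t>0$ from the convex core has area
\begin{equation}\label{steiner0}
2\pi\abs{\chi(\Sigma)} \cosh^2 t + L \sinh t\cosh t,
\end{equation}
and this is the only property of $L$ that we use. Define
\[
V^* := \vol(K_0,g) - \tfrac12 L.
\]
For $X=X_\Gamma$ this is the \emph{dual volume} of the convex core \cite{KS, Mazzoli}. Our exact results require the condition
\begin{equation}\tag{Z}\label{Z}
\text{no component of $\Omega$ has its boundary contained in a circle.}
\end{equation}
Equivalently, $K_\Gamma$ has nonempty interior and no component of $\del K_\Gamma$ is totally geodesic. For $\zeta\ne1$, let $\vartheta_\zeta\in[0,\frac\pi2]$ denote the angle between $\zeta-1$ and the imaginary axis.

\begin{theorem}\label{main.thm}
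Let $(X,g)$ have convex cocompact ends satisfying \eqref{Z}. As $R\to\infty$,
\begin{equation}\label{weyl}
\sum_{\substack{\zeta\in\calR_g\\ 0<\abs{\zeta-1}\le R}} \frac{\cos 3\vartheta_\zeta}{\abs{\zeta-1}^3}
= \frac{V^*}{\pi^2}\log R + o(\log R).
\end{equation}
Without \eqref{Z}, the formula holds with $\ge$ in place of equality.
\end{theorem}

The summand is $\re \lambda^{-3/2}$ for $\lambda = -(\zeta-1)^2$. For a closed manifold we would have $L=0$ and $\vartheta_\zeta=0$ for all but finitely many $\zeta$, and \eqref{weyl} would be the classical Weyl law in logarithmically averaged form. One consequence of Theorem~\ref{main.thm} is that, among manifolds satisfying \eqref{Z}, \emph{the resonance set determines the dual volume}.

We do not prove that $N_g(t)/t^3$ has a limit. We can, however, locate its logarithmic mean up to boundary terms. Let $W_{K_0} := \vol(K_0,g)/(6\pi^2)$ be the Weyl constant of the core.

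\begin{corollary}\label{count.cor}
There is a universal constant $c$ such that, for every $(X,g)$ with convex cocompact ends,
\[
2W_{K_0} - \frac{L}{6\pi^2} - o(1) \le \frac1{\log R}\int_1^R \frac{N_g(t)}{t^3}\,\frac{dt}{t}
\le 2W_{K_0} + c\bigl(\abs{\chi(\Sigma)} + L\bigr) + o(1).
\]
\end{corollary}

The upper bound has the same form as that of \cite{BP}, and the lower bound shows that the coefficient of $W_{K_0}$ is correct. If $\del K_\Gamma$ is incompressible, then $L$ is bounded by a multiple of $\abs{\chi(\Sigma)}$ \cite{Bridgeman}, so the error depends only on the topology.

For $X=X_\Gamma$ the Selberg zeta function is the continuation of
\[
Z(s) := \prod_{[\gamma]}\prod_{a,b\ge0}\Bigl(1 - e^{i(a-b)\theta_\gamma}e^{-(s+a+b)\ell_\gamma}\Bigr),
\]
where $[\gamma]$ runs over the primitive conjugacy classes and $\ell_\gamma+i\theta_\gamma$ is the complex length. Let $Z^*(s)$ denote the first nonzero Taylor coefficient of $Z$ at $s$.

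\begin{theorem}\label{zeta.thm}
Suppose that $X = X_\Gamma$ satisfies \eqref{Z}. For large $m\in\bbN$, the function $Z$ vanishes at $-m$ to order $\abs{\chi(X)}(m+1)^2$, and
\[
\lim_{m\to\infty} \frac{\log\abs{Z^*(-m)}}{m^3} = -\frac{V^*}{3\pi}.
\]
\end{theorem}

For closed manifolds the corresponding statement follows from the functional equation $Z(1-\nu) = Z(1+\nu)\exp(-\vol(X)\nu^3/3\pi)$. No explicit functional equation is available in infinite volume. The closest results we know of are the volume asymptotics of M\"uller \cite{Muller} for Ruelle zeta values on closed $3$-manifolds, and the formula of Guillarmou \cite{Gui09} relating zeta values to determinants of conformal Laplacians in even dimensions.

To prove these results we first show, in \S\ref{model.sec}, that the resonances correspond to the eigenvalues of a non-self-adjoint elliptic operator $P$ on a \emph{closed} manifold. This manifold consists of two copies of a convex neighborhood of $K_0$, joined by a neck on which the distance coordinate is complex, and the dual volume appears as the real part of the complex volume of one half. The neck passes through the de Sitter spacetime dual to the ends \cite{Scannell}. The link between hyperbolic and de Sitter scattering is due to Vasy \cite{Vasy}; doubled contours of a similar kind are used in holography \cite{GCL}, and complex hyperbolic volumes appear in \cite{CK}. In \S\ref{det.sec} we evaluate the determinant of $P+\nu^2-1$ for real $\nu$, up to the contribution of the small singular values, following the scheme of Hager--Sj\"ostrand \cite{HS}. The number of very small singular values is controlled by the area of the middle of the neck, which tends to zero as the neighborhood shrinks to $K_0$. The main difficulty is to bound them from below. We do this in \S\ref{int.sec} for integer $\nu$, where in dimension three the normalized scattering matrix is a nonnegative differential operator. The proofs are completed in \S\ref{weyl.sec}.

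\section{The closed model}\label{model.sec}

Throughout the paper we set $\nu := s-1$, so that the eigenvalue equation reads $(\Delta_g+\nu^2-1)u=0$.

\subsection{The doubled core}\label{double.sec}

A compact domain $K\subset X$ will be called \emph{admissible} if it contains $K_0$ in its interior, $\del K$ is smooth with positive definite shape operator $A$, and the corresponding domain in $X_\Gamma$ lifts to a convex set $\tilde K\subset\bbH^3$. Such domains exist (see Lemma~\ref{approx.lemma}). We put
\[
V^*(K) := \vol(K,g) - \frac12\int_{\del K}\tr A\>dA.
\]

Fix an admissible $K$. Let $r$ be the signed distance from $\del K$, and choose $\vep>0$ so that $\{r\le r_0\}$ is admissible for all $r_0\ge-2\vep$. In the hyperboloid model, the normal geodesic through $y\in\del\tilde K$ is $q(r,y) = q_y\cosh r + N_y\sinh r$. Hence, if $\mathrm{I}$ is the induced metric on $\del K$,
\begin{equation}\label{metric}
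g = dr^2 + \mathrm{I}(J_r\,\cdot,J_r\,\cdot),\qquad J_r := \cosh r + A\sinh r.
\end{equation}
This expression is entire in $r$, with period $i\pi$.

Let $\calC$ be a smooth curve in the $r$-plane that follows the real axis to the right up to $-\vep$ and then runs to $i\pi/2$. We require its unit tangent $\kappa_0$ to satisfy $0\le\arg\kappa_0<\frac\pi2$, except at the endpoint, where $\kappa_0=i$ and the curvature is nonzero. We also require that the union of $\calC$ with its mirror image under $r\mapsto\bar r+i\pi$ be smooth.

Define $M_+$ by attaching the collar $\calC\times\del K$ to $\{r\le-\vep\}$, and define $M_-$ in the same way using the conjugate curve. By periodicity the two halves glue along $Y:=\{r=\pm i\pi/2\}$ to form a closed manifold $M$. Through \eqref{metric}, the Laplacian induces a differential operator $P$ on $M$ with smooth complex coefficients. It is formally symmetric for the bilinear pairing defined by the complex volume $d\mu$, which equals $\det J_r\,dr\,dA$ on the collar. The reflection exchanging $M_\pm$ takes $P$ to its complex conjugate. On $Y$ we use the metric $\mathrm{I}(A\,\cdot,A\,\cdot)$, so that
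\begin{equation}\label{areaY}
\area(Y) = \int_{\del K}\det A\>dA.
\end{equation}

Let $\sigma\in\cinf(M)$ be odd under the reflection, positive on $M_+-Y$, and equal near $Y$ to the arclength along $\calC$ from $i\pi/2$. In a suitable frame, the principal symbol of $P$ on $M_+$ is
\[
p(\xi) = \sum_{j=0}^2\kappa_j^{-2}\xi_j^2.
\]
Here $\kappa_j=1$ on the Riemannian part, and on the collar $\kappa_j = \cosh r + a_j\sinh r$ for $j=1,2$, with $a_j$ the principal curvatures. For $r=\rho+i\theta$,
\[
\kappa_j = (\cosh\rho+a_j\sinh\rho)\cos\theta + i(\sinh\rho+a_j\cosh\rho)\sin\theta,
\]
and both brackets are positive by convexity. Thus $0\le\arg\kappa_j\le\frac\pi2-c\sigma$ for $j=0,1,2$ and some $c>0$. It follows that $P$ is elliptic. Moreover, with $m := ie^{-ic\sigma}$ and some $c'>0$,
\begin{equation}\label{sector}
\operatorname{sgn}(\sigma)\re\bigl(m(p+1)\bigr)\ge c'\abs\sigma(1+\abs\xi^2)\quad\text{on }T^*M.
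\end{equation}
Over $Y$ we have $p=-\xi_0^2-\abs{\xi'}_Y^2$, where $\xi'$ is the tangential part of $\xi$.

\subsection{Spectral operators}

Let $(x,z)\in\bbR_+\times\bbC$ be upper half-space coordinates on $\bbH^3$, and let $\abs{D}^2=-4\del\dbar$ be the flat Laplacian in $z$. A \emph{density of weight $a$} on $\Sigma$ is a function on $\Omega$ such that $f(z)=\abs{\gamma'(z)}^af(\gamma z)$ for $\gamma\in\Gamma$. To discuss holomorphic dependence on the weight, we trivialize these bundles by a fixed metric.

\subsubsection{De Sitter solutions}
A half-space of $\bbH^3$ corresponds, through its unit normal vector, to a point of de Sitter space. Let $X^*_K$ be the set of half-spaces disjoint from the interior of $\tilde K$, modulo $\Gamma$. The outward half-space tangent to $\{r=t\}$ at $q(t,y)$ has normal vector $-iq(t+i\pi/2,y)$. This identifies $X^*_K$ with $[0,\infty)_t\times\del K$, where $t$ is the distance from $\tilde K$, and identifies the de Sitter metric with $-g|_{r=t+i\pi/2}$. The slice $\{t=0\}$ is $Y$. The eigenvalue equation continues to the Klein--Gordon equation
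\begin{equation}\label{KG}
\Box w := \del_t^2w + \del_t(\log\det \dot J_t)\,\del_tw+\Delta_tw = (\nu^2-1)w,
\end{equation}
where $\Delta_t$ is the Laplacian of the slice. For two solutions, the form
\[
\omega(w,w') := \int_{t=\text{const}}(w'\del_tw-w\,\del_tw')\>dA_t
\]
is independent of the slice. As local coordinates we use the radius $\tau$ and center $z$ of the disk at infinity of the half-space.

\begin{lemma}\label{dS.lemma}
Let $\re\nu\ge0$ and $\nu\ne0$. For each smooth solution $w$ of \eqref{KG}, the coefficient of $\tau^{1-\nu}$ as $\tau\to0$ is a smooth density $f$ of weight $1-\nu$, which we call the leading coefficient. The solutions with $f=0$ are parametrized by the smooth densities $\varphi$ of weight $1+\nu$, as $w_0(\varphi)\sim\tau^{1+\nu}\varphi$. Furthermore,
\begin{equation}\label{pairing}
\omega(w,w_0(\varphi)) = 2\nu\int_\Sigma f\varphi.
\end{equation}
\end{lemma}
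\begin{proof}
In the coordinates $(\tau,z)$ the equation is $[(\tau\del_\tau-1)^2+\tau^2\abs D^2-\nu^2]w=0$. Let $j_\nu(t) := \Gamma(1+\nu)(t/2)^{-\nu}J_\nu(t)$, with $J_\nu$ the Bessel function. The Fourier multipliers
\[
\Phi_\pm := \tau^{1\pm\nu}j_{\pm\nu}(\tau\abs D)
\]
solve the equation, and their Wronskian with respect to $\tau\del_\tau$ is $2\nu\tau^2$. Near $\nu=k\in\bbN$ we remove the pole of $\Phi_-$ by subtracting a multiple of $(\nu-k)^{-1}\abs D^{2k}\Phi_+$.

By the Paley--Wiener theorem, $\Phi_\pm$ and $\del_\tau\Phi_\pm$ are convolutions with distributions supported in $\{\abs z\le\tau\}$. They can therefore be applied to locally defined functions. Taking Wronskians shows that, near a point of $\Omega$ and for small $\tau$, every smooth solution is uniquely of the form $\Phi_-f+\Phi_+\varphi$ with $f$ and $\varphi$ smooth.

A M\"obius map sends $(\tau,z)$ to $(\abs{\gamma'}\tau+O(\tau^3),\gamma z+O(\tau^2))$. Hence $f$ is a density, and so is $\varphi$ when $f=0$. The local solutions $\Phi_+\varphi$ thus patch together for large $t$, and they extend to $t\ge0$ by solving the Cauchy problem. Letting $t\to\infty$ gives \eqref{pairing}.
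\end{proof}

\subsubsection{Poisson operator and scattering matrix}
Call $\nu$ \emph{regular} if $\re\nu\ge0$, $\nu\ne0$, and $1-\nu^2$ is not an $L^2$ eigenvalue of $\Delta_g$. This excludes finitely many points of the closed half-plane. For regular $\nu$ and a smooth density $f$ of weight $1-\nu$, the Poisson operator \cite{GrZ} gives a solution $u=E(\nu)f$ of the eigenvalue equation, holomorphic in $\nu$, with
\[
u = x^{1-\nu}(f+O(x^2)) + x^{1+\nu}(S(\nu)f+O(x^2)).
\]
For $\nu\in\bbN$ the second term acquires a logarithm and $S(\nu)$ has a pole. We work with the normalization
\[
T(\nu) := -\sin(\pi\nu)S(\nu),
\]
which is a holomorphic family of elliptic operators of order $2\nu$, invertible for $\re\nu=0$.

Let $\Rsc$ be the union of $\calR_g$ with the points $1-k$, $k\in\bbN$, each repeated $\dim\ker T(k)$ times. By Guillarmou \cite[Thm.~1.1]{Gui05}, for regular $\nu$ the null multiplicity of $T$ at $\nu$, in the sense of Gohberg--Sigal, equals the multiplicity of $1-\nu$ in $\Rsc$.

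\begin{lemma}\label{ext.lemma}
For regular $\nu$, the function $u=E(\nu)f$ extends holomorphically in $r$ to $\{\re r>-2\vep,\ \abs{\im r}<\frac\pi2\}$, smoothly up to $\im r=\pm\frac\pi2$. The boundary values
\[
w_\pm(f) := e^{\pm i\pi(1-\nu)/2}\,u(t\pm i\pi/2,y)
\]
depend only on the half-space corresponding to $(t,y)$, and not on $K$. They solve \eqref{KG} with leading coefficient $f$, and
\begin{equation}\label{jump}
w_+(f)-w_-(f) = 2i\,w_0(T(\nu)f).
\end{equation}
For $k\in\bbN$,
\begin{equation}\label{Tk}
T(k) = \frac{\pi}{k!\,(k-1)!}(-\del\dbar)^k.
\end{equation}
\end{lemma}
\begin{proof}
Let $H$ be a half-space at positive distance from the convex hull of the limit set, and choose coordinates in which it is a half-ball. Take $\psi\in\cinf_0(\{x\ge0\})$ equal to $1$ near $\overline H$ and supported away from the closure of the hull. Green's formula on $\{x>\delta\}$ gives, as $\delta\to0$,
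\begin{equation}\label{green}
\psi u = \calP(\psi f) + \int_{\bbH^3}G_\nu(\cdot,q')\,[\Delta,\psi]u(q')\>dq'.
\end{equation}
Here $G_\nu = e^{-\nu d}/(4\pi\sinh d)$, with $d$ the distance, and
\[
\calP\phi(x,z) := \frac\nu\pi\int_\bbC\Bigl(\frac{x}{x^2+\abs{z-z'}^2}\Bigr)^{1+\nu}\phi(z')\>dz'.
\]
The integral in \eqref{green} converges because $[\Delta,\psi]u=O(x^{2-\re\nu})$ and $G_\nu=O({x'}^{1+\re\nu})$.

Suppose that the tangent half-space at $q=q(\rho,y)$, with normal $N$, lies in the interior of $\{\psi=1\}$. We have $q(\rho+i\theta,y)=q\cos\theta+iN\sin\theta$. For $q'$ in the support of $d\psi$,
\[
\cosh d = -\brak{q(\rho+i\theta,y),q'} = a\cos\theta+ib\sin\theta,
\]
where $a>1$, $b>0$, and $a,b\asymp1/x'$. This avoids $(-\infty,1]$ for $\abs\theta\le\frac\pi2$, so the second term in \eqref{green} is holomorphic near these points.

The kernel of $\calP$ is a multiple of $(-\brak{q(\rho+i\theta,y),\eta})^{-1-\nu}$, with $\eta$ the null vector representing $z'$. The expression in parentheses has positive real part for $\abs\theta<\frac\pi2$. At $\theta=\pm\frac\pi2$ it equals $\mp i\brak{N,\eta}$, which vanishes simply along a circle. Integration by parts across this circle shows that the first term is smooth up to $\theta=\pm\frac\pi2$, with boundary values depending only on $N$. The equation \eqref{KG} follows by analytic continuation.

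To compute the boundary values at $(\tau,z)$, we use the vertical geodesic $x=\tau e^{-r}$, on which they correspond to $x=\mp i\tau$. For $\re x\ge0$ we have $\calP=x^{1-\nu}m_\nu(x\abs D)$, where
\begin{equation}\label{mnu}
m_\nu(\lambda) := \frac{e^{-\lambda}}{\Gamma(2\nu)}\int_0^\infty e^{-t}\bigl(t(t+2\lambda)\bigr)^{\nu-\frac12}\>dt
\end{equation}
is $2^{1-\nu}\lambda^\nu/\Gamma(\nu)$ times the Macdonald function of order $\nu$. For $\nu\notin\bbN$,
\[
\calP = x^{1-\nu}j_{-\nu}(ix\abs D) + x^{1+\nu}j_\nu(ix\abs D)\,\frac{\Gamma(-\nu)}{\Gamma(\nu)}\Bigl(\frac{\abs D}2\Bigr)^{2\nu}.
\]
For small $x$, the second term in \eqref{green} is $x^{1+\nu}$ times a holomorphic function of $x^2$, and it has no pole at $\nu\in\bbN$. This proves \eqref{Tk}. It also shows that
\[
w_\pm(f)=\Phi_-f+e^{\mp i\pi\nu}\Phi_+S(\nu)f
\]
for $\nu\notin\bbN$. The remaining claims follow for these $\nu$, and for $\nu\in\bbN$ by continuity.
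\end{proof}

\subsection{Eigenvalues and resonances}

To a smooth solution of $(P+\nu^2-1)u=0$ on $M_\pm$ we associate the solution of \eqref{KG} with Cauchy data $(u,\del_ru)|_Y$.

\begin{lemma}\label{half.lemma}
For regular $\nu$, this map is a bijection from the smooth solutions on $M_\pm$ to the space of all $w_\pm(f)$. Moreover, $\omega(w_\pm(f),w_\pm(f'))=0$.
\end{lemma}
\begin{proof}
Consider $M_+$. Every $w_+(f)$ is attained, by Lemma~\ref{ext.lemma}. By Green's formula on $M_+$, the form $\omega$ vanishes on the image of the map.

Let $w$ be in the image, with leading coefficient $f$. Then $w-w_+(f)=w_0(\varphi)$ for some $\varphi$, and this solution is also in the image. It is thus $\omega$-orthogonal to every $w_+(f')$, and \eqref{pairing} gives $\varphi=0$.

For injectivity, observe that on the collar the roots $\xi_0$ of $p$ are simple and non-real when $\xi'\ne0$. Calder\'on's uniqueness theorem \cite{Calderon} therefore applies across each slice $\{r=\text{const}\}$. A solution with zero Cauchy data vanishes on the collar, and then on all of $M_+$ by the usual unique continuation.
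\end{proof}

\begin{theorem}\label{model.thm}
The operator $P$ has discrete spectrum. For regular $\nu$, the algebraic multiplicity of $1-\nu^2$ as an eigenvalue of $P$ equals the multiplicity of $1-\nu$ in $\Rsc$.
\end{theorem}
\begin{proof}
A solution on $M$ is a pair of solutions on $M_\pm$ with the same Cauchy data. By Lemma~\ref{half.lemma} it is a pair $f_\pm$ with $w_+(f_+)=w_-(f_-)$. Comparing leading coefficients gives $f_+=f_-$, and then \eqref{jump} yields
\begin{equation}\label{kernels}
\ker(P+\nu^2-1)\cong\ker T(\nu).
\end{equation}
The right side is trivial for $\re\nu=0$. Since $P$ is elliptic and formally symmetric, it has index zero, and so its spectrum is discrete.

Now let $\nu_0$ be regular with $\re\nu_0>0$. All of the operators used in Lemmas~\ref{dS.lemma}--\ref{half.lemma} are holomorphic in $\nu$. The proof of \eqref{kernels} therefore applies without change to Taylor series in $\nu-\nu_0$, modulo $(\nu-\nu_0)^N$, with smooth coefficients. (The uniqueness theorem is applied to one coefficient at a time.) For large $N$, the dimension of the kernel of a holomorphic elliptic family on such series is its null multiplicity at $\nu_0$. For $P+\nu^2-1$ this is the algebraic multiplicity of the eigenvalue.
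\end{proof}

Fix $\lambda_0\in\bbR$ such that $B:=(P+\lambda_0)^{-1}$ exists. This is a classical pseudodifferential operator of order $-2$, so its singular values are $O(j^{-2/3})$. By Weyl's inequality, $\Rsc$ has $O(t^3)$ points in a disk of radius $t$. We can thus form the even entire function
\begin{equation}\label{D.def}
D(\nu) := \prod_{\zeta\in\Rsc,\ \zeta\ne1}\Bigl(1-\frac{\nu^2}{(\zeta-1)^2}\Bigr)\exp\frac{\nu^2}{(\zeta-1)^2},
\end{equation}
which satisfies $\log\abs{D(\nu)}\le C(1+\abs\nu^3)$. The regularized determinant $\det_2(1+\lambda B)$, with $\lambda:=\nu^2-1-\lambda_0$, has the same zeros up to a finite set. Both functions have order at most $\frac32$ in $\lambda$, so Hadamard's theorem gives
\begin{equation}\label{D.det}
\log\abs{D(\nu)} = \log\abs{{\det}_2(1+\lambda B)}+O(\nu^2),\qquad\nu\to+\infty.
\end{equation}
The left side is independent of $K$, and the error is of lower order than $\nu^3$.

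\section{Growth of the determinant}\label{det.sec}

In this section $K$ is fixed, constants may depend on $K$, and $\nu$ is large and real. Set
\[
h := (\nu^2-1)^{-\frac12},\qquad Q := h^2P+1.
\]
Norms are taken with respect to a smooth positive density on $M$, equal to $d\sigma\,dA_Y$ near $Y$. We use the standard semiclassical calculus \cite{Zworski}, with $H^2_h$ the semiclassical Sobolev space. Let $n_h(t)$ be the number of singular values of $1+\lambda B$ in $[0,t]$.

\subsection{The leading term}

\begin{prop}\label{szego.prop}
There are numbers $I_\delta$, for $0<\delta<\frac12$, such that
\[
-\int_0^\delta n_h(t)\frac{dt}t - o(\nu^3)\le\log\abs{D(\nu)}-I_\delta\nu^3\le o(\nu^3)
\]
for each $\delta$, and $I_\delta\to-V^*(K)/3\pi$ as $\delta\to0$.
\end{prop}
\begin{proof}
Choose a smooth function $F$ on $[0,\infty)$, constant near $0$, with $0\le tF'(t)\le1$ and $F(t)=\log t$ for $t\ge1$. Put $F_\delta(t):=\log\delta^2+F(t/\delta^2)$. For a Hilbert--Schmidt operator $U$, define
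\[
\Lambda_\delta(U) := \tfrac12\tr\bigl[F_\delta(\abs{1+U}^2)-U-U^*\bigr].
\]
With $\log$ in place of $F_\delta$, this expression would equal $\log\abs{\det_2(1+U)}$. Since $0\le\frac12(F_\delta-\log)(t^2)\le\log^+(\delta/t)$, we have
\[
0\le\Lambda_\delta(\lambda B)-\log\abs{{\det}_2(1+\lambda B)}\le\int_0^\delta n_h(t)\frac{dt}t.
\]
By \eqref{D.det}, the first claim follows once we show that
\begin{equation}\label{Idelta}
h^3\Lambda_\delta(\lambda B)\to I_\delta := \frac1{(2\pi)^3}\int_{T^*M}\Bigl[\tfrac12F_\delta(\abs{1+p^{-1}}^2)-\re p^{-1}\Bigr].
\end{equation}

Let $\Delta_M$ be the Laplacian of a Riemannian metric on $M$, and let $\chi\in\cinf_0(\bbR;[0,1])$ equal $1$ near $0$. For $\eta>0$,
\[
U_\eta:=\lambda B\bigl(1-\chi(h^2\Delta_M/\eta^2)\bigr)
\]
is a semiclassical operator of order $-2$. Write $F_\delta(1+t)=t+t^2F_1(t)$ and $V:=\abs{1+U_\eta}^2-1$, so that
\[
2\Lambda_\delta(U_\eta)=\tr\bigl[U_\eta^*U_\eta+V^2F_1(V)\bigr].
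\]
We have $\norm V=O(1)$ and $\tr V^2=O(h^{-3})$, so we may approximate $F_1$ uniformly by polynomials and apply the semiclassical trace formula. This proves \eqref{Idelta} for $U_\eta$, with $p^{-1}$ replaced by $(1-\chi(\abs\xi^2/\eta^2))p^{-1}$. The resulting integral tends to $I_\delta$ as $\eta\to0$.

It remains to compare $U_\eta$ with $\lambda B$. The difference has rank $N\le C\eta^3h^{-3}$, so its trace is $O(\lambda N^{1/3})=O(\eta h^{-3})$. The spectral shift function of the pair $\abs{1+\lambda B}^2$, $\abs{1+U_\eta}^2$ is bounded by $2N$. For $t\ge4$ it is also bounded by $Ch^{-3}t^{-3/4}$, by the decay of the singular values of $B$. Since $0\le F_\delta'(t)\le1/t$ and $F_\delta'$ vanishes near $0$, Krein's trace formula gives
\[
h^3\abs{\Lambda_\delta(\lambda B)-\Lambda_\delta(U_\eta)}\le C\eta+C_\delta\eta^3\log(1/\eta).
\]
This completes the proof of \eqref{Idelta}.

As $\delta\to0$, the function $F_\delta$ decreases to $\log$. From
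\begin{equation}\label{integral}
\int_0^\infty\bigl(\log(1+x^2)-x^2\bigr)\frac{dx}{x^4}=-\frac\pi3
\end{equation}
we obtain
\[
\int_{\bbR^3}\bigl(\log(1+p^{-1})-p^{-1}\bigr)\>d\xi=-\frac{4\pi^2}3\kappa_0\kappa_1\kappa_2,
\]
first for $\kappa_j>0$, and then by analytic continuation for $0\le\arg\kappa_j<\frac\pi2$. The two halves of $M$ contribute equally, so $I_\delta\to-\re\mu(M_+)/3\pi$. Finally, by Cauchy's theorem,
\[
\mu(M_+)=\vol(K)+\int_{\del K}\int_0^{i\pi/2}\bigl(\cosh^2r+\tr A\,\sinh r\cosh r+\det A\,\sinh^2r\bigr)\>dr\>dA.
\]
Only the middle term of the integrand contributes to the real part, which is therefore $V^*(K)$.
\end{proof}

\subsection{Singular value estimates}

\begin{lemma}\label{dirichlet.lemma}
For small $h$, the Dirichlet problem for $Q$ on $M_\pm$ is uniquely solvable, and $\norm w_{H^2_h}\le Ch^{-1}\norm{Qw}$ for $w\in H^2\cap H^1_0(M_\pm)$.
\end{lemma}
\begin{proof}
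The Dirichlet problem is elliptic and formally symmetric. It thus has index zero, and
\begin{equation}\label{elliptic}
\norm w_{H^2_h}\le C(\norm{Qw}+\norm w).
\end{equation}
It suffices to rule out, for small $h$, a function on $M_+$ with $\norm w=1$ and $\norm{Qw}\le h$.

Integrating by parts in $\re\brak{mQw,w}$ and using \eqref{sector}, we find that $\int\sigma\abs w^2\le Ch$. Hence, for some fixed $a$,
\begin{equation}\label{concentrate}
\norm w_{L^2(\sigma<ah)}\ge\tfrac12.
\end{equation}
We also have $\norm{\sigma w}\le Ch^{1/2}$, and \eqref{elliptic} improves this to $\norm{\sigma w}_{H^2_h}\le Ch^{1/2}$. Let $w_1$ be the product of $w$ with a fixed cutoff equal to $1$ near $Y$, regarded as a function on $\bbR_+\times Y$. Freezing the coefficients at $Y$ gives
\[
\norm{Q_0w_1}\le Ch^{1/2},\qquad Q_0:=h^2\del_\sigma^2-h^2\Delta_Y+1.
\]

Expand $w_1$ in eigenfunctions of $\Delta_Y$, and take the sine transform in $\sigma/h$ with dual variable $\xi_0$. On each mode $Q_0$ becomes multiplication by $b-\xi_0^2$, for some $b\in\bbR$. The set where $\abs{b-\xi_0^2}\le\delta$ and $\xi_0\ge0$ has measure at most $\sqrt{2\delta}$. Splitting $w_1$ accordingly, we obtain
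\[
\norm{w_1}_{L^2(\sigma<ah)}\le Ca^{\frac12}\delta^{\frac14}+\delta^{-1}\norm{Q_0w_1}.
\]
This contradicts \eqref{concentrate} if we take first $\delta$ and then $h$ small.
\end{proof}

Let $\Pi$ be the spectral projection of $h^2\Delta_Y$ for the interval $[0,4]$. By the Weyl law on $Y$,
\begin{equation}\label{rank}
\rank\Pi=\bigl(\pi^{-1}\area(Y)+o(1)\bigr)h^{-2}.
\end{equation}

\begin{lemma}\label{count.lemma}
For small $h$ and $w\in H^2(M)$,
\begin{equation}\label{low.modes}
\norm w\le Ch^{-3}\bigl(\norm{Qw}+\norm{\Pi(w|_Y)}\bigr).
\end{equation}
Moreover, $n_h(h^4)\le\rank\Pi$, and $n_h(t)\le C(t+h)^{\frac12}h^{-3}$ for $t\le\frac12$.
\end{lemma}
\begin{proof}
Put $v:=w|_Y$. Subtracting an $H^2$ extension of $v$ and applying Lemma~\ref{dirichlet.lemma} gives
\[
\norm w\le Ch^{-1}(\norm{Qw}+\norm v_{H^{3/2}}).
\]
By \eqref{sector}, the symbol $p+1$ vanishes only over $Y$, on the compact set $\xi_0^2+\abs{\xi'}^2=1$. Let $U$ be microlocally equal to the identity near this set, with compact microsupport in $\{\abs{\xi'}^2<2\}$. Then
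\[
\norm{(1-U)w}_{H^2_h}\le C\norm{Qw}+O(h^\infty)\norm w,
\]
and $(1-\Pi)(Uw)|_Y$ is $O(h^\infty)\norm w$ in every Sobolev norm. Hence
\[
\norm{(1-\Pi)v}_{H^{3/2}}\le Ch^{-2}\norm{Qw}+O(h^\infty)\norm w,
\]
and \eqref{low.modes} follows.

Next, note that $(1+\lambda B)(P+\lambda_0)=h^{-2}Q$ and $h^2\norm{(P+\lambda_0)w}\le\norm{Qw}+2\norm w$. For $t\le\frac12$ there is therefore a subspace of $H^2(M)$, of dimension $n_h(t)$, on which
\begin{equation}\label{quasi}
\norm{Qw}\le4t\norm w.
\end{equation}
For $t=h^4$, the map $w\mapsto\Pi(w|_Y)$ is injective on this subspace by \eqref{low.modes}. This gives the first bound on $n_h$.

For general $t$, ellipticity gives $\norm{h\nabla w}\le C\norm w$ on the subspace. Applying \eqref{sector} to $\re\brak{\sigma mQw,w}$ gives $\norm{\sigma w}^2\le C(t+h)\norm w^2$. So at least half of the mass of $w$ lies in $\{\abs\sigma\le\ell\}$, where $\ell=C(t+h)^{1/2}$. Multiplication by a cutoff at scale $\ell$ then maps the subspace injectively into $H^1_0(\{\abs\sigma<2\ell\})$, with Rayleigh quotients $O(h^{-2})$. By the min-max principle its dimension is $O(\ell h^{-3})$.
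\end{proof}

\section{Estimates at integer points}\label{int.sec}

In this section we assume \eqref{Z} and take $\nu=k\in\bbN$ with $k\ge2$. Fix an admissible domain $K_1$. It is essential that the constants $C$ below depend only on $X$, $K_1$, and fixed compact sets and coordinate charts. Constants which also depend on $K$ are written $C_K$.

Let $f$ be a density of weight $1-k$. By Bol's identity, $\del^k$ intertwines the M\"obius actions, and $\abs{\del^kf}^2$ is a density of weight $2$. We can therefore integrate by parts in \eqref{Tk} to obtain
\begin{equation}\label{knorm}
\norm f_k^2 := \int_\Sigma\bar f\,T(k)f=\frac\pi{k!\,(k-1)!}\int_\Sigma\abs{\del^kf}^2=\frac\pi{k!\,(k-1)!}\int_\Sigma\abs{\dbar^kf}^2.
\end{equation}
We will use cutoff functions depending on $k$ and satisfying
\begin{equation}\label{cutoff}
\abs{\del^\alpha\chi}\le C(Ck)^{\abs\alpha}\quad\text{for }\abs\alpha\le2k,
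\end{equation}
as in \cite[Thm.~1.4.2]{Hormander}. Here $\del^\alpha$ denotes an arbitrary real partial derivative.

\subsection{A Poincar\'e inequality}

\begin{lemma}\label{poincare.lemma}
In any M\"obius coordinate $z$, and on any compact subset of $\Omega\cap\bbC$,
\[
\abs{\del^\alpha f}\le C^kk^{\abs\alpha}\norm f_k\quad\text{for }\abs\alpha\le k-2.
\]
In particular, $T(k)$ is injective.
\end{lemma}
\begin{proof}
Let $\calF_k$ be the span of the monomials $z^a\bar z^b$ with $0\le a,b<k$, normed by the supremum over the unit disk. The group ${\rm PSL}(2,\bbC)$ acts on it by $\gamma^*\phi=\abs{\gamma'}^{1-k}\phi\circ\gamma$. By Bernstein's inequality for polynomials, replacing this norm by the supremum over another fixed disk, or by the largest coefficient, costs a factor $C^k$. Each fixed element of the group or of its Lie algebra acts with norm at most $C^k$.

We first show that for each disk $U$ with $\overline U\subset\Omega\cap\bbC$ there is $\phi_U\in\calF_k$ such that
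\begin{equation}\label{local}
\abs{\del^\alpha(f-\phi_U)}\le C^kk^{\abs\alpha}\norm f_k\quad\text{on }U,\qquad\abs\alpha\le k-2.
\end{equation}
We use an averaged Taylor polynomial, as in \cite{DS}. Set
\[
f_w(z):=\sum_{a,b<k}\frac{\del^a\dbar^bf(w)}{a!\,b!}(z-w)^a(\bar z-\bar w)^b,\qquad\phi_U:=\int\chi(w)f_w\>dw,
\]
where $\chi\in\cinf_0(U)$ is real, has integral $1$, and satisfies \eqref{cutoff}. The derivative of $f_w$ in $w$ telescopes to
\[
\del_wf_w(z)=\frac{(z-w)^{k-1}}{(k-1)!}\sum_{b<k}\frac{(\bar z-\bar w)^b}{b!}\,\dbar^b\del^kf(w),
\]
and similarly for $\dbar_w$. Since $f_z(z)=f(z)$, integration along the segments ending at $z$ gives
\[
f(z)-\phi_U(z)=\int\bigl[\Theta(z,w)\,\del_wf_w(z)+\overline{\Theta(z,w)}\,\dbar_wf_w(z)\bigr]\>dw,
\]
where
\[
\Theta(z,w):=(z-w)\int_1^\infty\chi(z+t(w-z))\,t\>dt.
\]
For $z\in U$, this kernel has compact support in $w\in U$. Its derivatives of order $j\le2k$ are bounded by $C(Ck)^j\abs{z-w}^{-1-j}$.

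In the term with index $b$, integrate by parts $b$ times, and then apply $\del^\alpha_z$. The resulting kernel acts on $\del^kf$ or $\dbar^kf$, and after summation over $b$ it is bounded by
\[
\frac{C^k}{(k-1)!}\sum_{b<k}\frac{(Ck)^{b+\abs\alpha}}{b!}\abs{z-w}^{k-2-\abs\alpha}\le C^kk^{\abs\alpha-k}.
\]
By \eqref{knorm}, the norms of $\del^kf$ and $\dbar^kf$ in $L^2(U)$ are at most $Ck^k\norm f_k$. This proves \eqref{local}.

It remains to bound $\phi_U$. Let $\Gamma'$ be the stabilizer of the component of $\Omega$ containing $U$. For overlapping disks, \eqref{local} gives $\norm{\phi_U-\phi_{U'}}\le C^k\norm f_k$. Joining a point of $U$ to its image under $\gamma$ by a chain of disks, and using $\gamma^*f=f$, we obtain
\begin{equation}\label{almost}
\norm{\gamma^*\phi_U-\phi_U}\le C^k\norm f_k
\end{equation}
for each fixed $\gamma\in\Gamma'$.

If $\gamma$ is loxodromic, let $Y_\gamma$ be the generator of the pure translations along its axis. In a coordinate where $\gamma z=\beta z$, both operators are diagonal on monomials. The eigenvalue of $Y_\gamma$ on $z^a\bar z^b$ is $a+b+1-k$, and that of $\gamma^*$ has modulus $\abs\beta^{a+b+1-k}$. Since $\abs\beta\ne1$,
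\[
\norm{Y_\gamma\phi}\le C^k\norm{\gamma^*\phi-\phi}\quad\text{for }\phi\in\calF_k.
\]
The limit set of $\Gamma'$ is the boundary of the component, so \eqref{Z} implies that $\Gamma'$ is Zariski dense in ${\rm SO}(3,1)$. The real span of the $Y_\gamma$, $\gamma\in\Gamma'$, is invariant under $\Gamma'$, and hence is an ideal in the simple Lie algebra $\mathfrak{so}(3,1)$. So finitely many of the $Y_\gamma$ form a basis. The Casimir element acts on $\calF_k$ as a fixed nonzero multiple of $k^2-1$. Expressing it in this basis and using \eqref{almost} gives $\norm{\phi_U}\le C^k\norm f_k$. The lemma now follows from \eqref{local} and Cauchy's estimates for $\phi_U$.
\end{proof}

\subsection{Resolvent estimate}

\begin{lemma}\label{trace.lemma}
There is a constant $C_1$ such that, for each admissible $K\subset K_1$ and all sufficiently large $k$ (depending on $K$),
\[
\norm{w_+(f)|_Y}_{H^{-3}(Y)}\le e^{C_1k}\norm f_k.
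\]
\end{lemma}
\begin{proof}
We first estimate $u=E(k)f$ on $X$. Let $r_1$ be the distance from $K_1$. Choose $\Psi\in\cinf(X)$ with $\abs{d\Psi}<1$ and $\Psi=\log\cosh r_1$ for $r_1\ge1$. With $a=k-1$,
\[
(\Delta_g+k^2-1)e^{a\Psi}=\bigl[a^2(1-\abs{d\Psi}^2)+a(2+\Delta_g\Psi)\bigr]e^{a\Psi}.
\]
We have $1-\abs{d\Psi}^2\ge ce^{-2r_1}$, and $2+\Delta_g\Psi=O(e^{-2r_1})$ by \eqref{metric}. So the right side is positive for large $k$. The function $e^{-a\Psi}u$ extends continuously to $\Sigma$, where it is bounded by $C^k\norm f_k$ by Lemma~\ref{poincare.lemma}. The maximum principle and interior gradient estimates now give
\begin{equation}\label{u.bound}
\abs u+\abs{du}\le C^ke^{a\Psi}\norm f_k.
\end{equation}

Next we estimate $w=w_+(f)$ on the slab $\mathcal S:=\{1\le t_1\le2\}$, where $t_1$ is the time coordinate of $X^*_{K_1}$. A neighborhood of $\mathcal S$ is covered by finitely many charts in which \eqref{green} applies, and we choose the cutoffs $\psi$ to satisfy \eqref{cutoff}. In the second term of \eqref{green} we have $\abs{G_k}\le C^k{x'}^{1+k}$, and \eqref{u.bound} gives $\abs{[\Delta,\psi]u}\le C^k{x'}^{2-k}\norm f_k$. That term is therefore bounded by $C^k\norm f_k$.

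For the first term, insert $\abs{t+2\lambda}\le(t+k)(1+2\abs\lambda/k)$ in \eqref{mnu} to get
\[
\abs{m_k(\lambda)}\le e^k(1+2\abs\lambda/k)^k\quad\text{for }\re\lambda\ge0.
\]
By Lemma~\ref{poincare.lemma}, $\norm{(1+\abs D/k)^{k-2}\psi f}_{L^2}\le C^k\norm f_k$. Together these bounds show that
\begin{equation}\label{slab}
\norm w_{H^{-2}}\le C^k\norm f_k\quad\text{near }\mathcal S.
\end{equation}

Finally we pass from $\mathcal S$ to $Y$. Given $v\in\cinf(Y)$, let $w'$ solve \eqref{KG} with Cauchy data $(0,v)$. Let $\chi$ be a fixed function of $t_1$, equal to $1$ before $\mathcal S$ and $0$ after it. By Green's formula,
\begin{equation}\label{smear}
\Bigl|\int_Ywv\Bigr|=\abs{\omega(w,w')}=\Bigl|\int_{\mathcal S}w\,[\Box,\chi]w'\Bigr|\le C^k\norm f_k\norm{w'}_{H^3(\mathcal S)}.
\end{equation}
Recall that $t$ is the distance of a half-space from $\tilde K$. Since $K_0\subset K\subset K_1$, the slab lies in $\{0\le t\le T\}$ with $T$ independent of $K$.

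The energy $\mathcal E:=\norm{\del_tw'}^2+\norm{\nabla w'}^2+k^2\norm{w'}^2$ of a slice satisfies $\mathcal E'\le(2k+C_K)\mathcal E$. The same estimate holds when tangential derivatives up to order three are included, because the commutators do not involve $k$. Using the equation for the higher time derivatives, we obtain
\[
\norm{w'}_{H^3(\mathcal S)}\le C_Kk^4e^{Tk}\norm v_{H^3}.
\]
Inserting this in \eqref{smear} proves the lemma.
\end{proof}

\begin{prop}\label{resolvent.prop}
There is a constant $C_0$ such that, for each admissible $K\subset K_1$ and all sufficiently large $k$ (depending on $K$), the operator $Q$ at $\nu=k$ satisfies
\[
\norm w\le e^{C_0k}\norm{Qw}\quad\text{for }w\in H^2(M).
\]
\end{prop}
\begin{proof}
We may assume that $w$ is smooth. Let $v=w|_Y$. On $M_\pm$, subtract from $w$ the solution of the Dirichlet problem with right side $Qw$. This leaves solutions of $Qu_\pm=0$ with $u_\pm|_Y=v$. By Lemma~\ref{dirichlet.lemma}, the jump $G:=(\del_ru_+-\del_ru_-)|_Y$ satisfies
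\[
\norm G\le C_Kh^{-3}\norm{Qw}.
\]

By Lemma~\ref{half.lemma}, the Cauchy data of $u_+$ and $u_-$ are those of $w_+(f)$ and $w_-(f')$, for some $f$ and $f'$. Since $\nu$ is real, $\overline{w_-(f')}=w_+(\bar f')$, and so $\omega(w_+(f),\overline{w_-(f')})=0$. This says that $\int_Y\bar v\,\del_ru_-$ is the complex conjugate of $\int_Y\bar v\,\del_ru_+$. Using \eqref{jump} and \eqref{pairing}, we find that
\[
\int_Y\bar v\,G=\omega\bigl(w_+(f),\overline{w_+(f)}\bigr)=\omega\bigl(w_+(f),w_+(\bar f)-2iw_0(T(k)\bar f)\bigr)=-4ik\norm f_k^2.
\]
Thus $\norm f_k^2\le\norm v\norm G$. By Lemma~\ref{trace.lemma}, the trace theorem, and ellipticity,
\[
\norm{\Pi v}^2\le C_Kh^{-6}\norm v^2_{H^{-3}}\le e^{(2C_1+1)k}\bigl(\norm w+\norm{Qw}\bigr)\norm{Qw}
\]
for large $k$. Substituting this in \eqref{low.modes} gives the result, with $C_0=2C_1+3$.
\end{proof}

\section{Weyl asymptotics}\label{weyl.sec}

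\subsection{Passing to the convex core}

\begin{lemma}\label{approx.lemma}
There are admissible domains $K_j$ converging to $K_0$ in the Hausdorff sense. For these domains, $V^*(K_j)\to V^*$ and $\area(Y_j)\to0$.
\end{lemma}
\begin{proof}
By Labourie \cite[Thm.~2]{Labourie}, the ends are foliated by smooth, strictly convex surfaces of constant curvature in $(-1,0)$, which converge to $\del K_\Gamma$ as the curvature tends to $-1$. These surfaces bound the domains $K_j$.

By \eqref{metric}, the $t$-neighborhood of $K_j$ has volume
\[
\vol(K_j)+\int_0^t\bigl(a_j\cosh^2r+b_j\sinh r\cosh r+c_j\sinh^2r\bigr)\>dr,
\]
where $a_j$, $b_j$, $c_j$ are the integrals of $1$, $\tr A$, $\det A$ over $\del K_j$. For each $t>0$ this converges to the volume of the $t$-neighborhood of $K_0$, which is given by \eqref{steiner0}. The four functions of $t$ appearing here are linearly independent, so the coefficients converge. Thus $\vol(K_j)\to\vol(K_0)$, $b_j\to L$, and $c_j\to0$. By \eqref{areaY}, $c_j=\area(Y_j)$.
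\end{proof}

\begin{prop}\label{D.prop}
The canonical product \eqref{D.def} satisfies
\[
\limsup_{\nu\to+\infty}\frac{\log\abs{D(\nu)}}{\nu^3}\le-\frac{V^*}{3\pi}.
\]
If \eqref{Z} holds, then $k^{-3}\log\abs{D(k)}\to-V^*/3\pi$ as $k\to\infty$ in $\bbN$.
\end{prop}
\begin{proof}
Proposition~\ref{szego.prop} gives the first claim with $V^*(K)$ in place of $V^*$, for every admissible $K$. Since $D$ is independent of $K$, we can apply Lemma~\ref{approx.lemma}.

Now assume \eqref{Z}, and let $K\subset K_1$ and $\nu=k$. By Proposition~\ref{resolvent.prop} and \eqref{quasi}, we have $n_h(t)=0$ for $t<\frac14e^{-C_0k}$. We split the integral in Proposition~\ref{szego.prop} at $t=h^4$, and apply Lemma~\ref{count.lemma} and \eqref{rank}:
\[
\begin{split}
\int_0^\delta n_h(t)\frac{dt}t&\le(C_0k+\log4)\rank\Pi+C_Kh^{-3}\int_{h^4}^\delta(t+h)^{\frac12}\frac{dt}t\\
&\le\Bigl(\frac{C_0}\pi\area(Y)+C_K\delta^{\frac12}+o(1)\Bigr)k^3.
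\end{split}
\]
Letting $k\to\infty$ and then $\delta\to0$ yields
\[
\liminf_{k\to\infty}\frac{\log\abs{D(k)}}{k^3}\ge-\frac{V^*(K)}{3\pi}-\frac{C_0}\pi\area(Y).
\]
The constant $C_0$ is independent of $K$, so Lemma~\ref{approx.lemma} finishes the proof.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Let $D_\zeta$ be the factor in \eqref{D.def} corresponding to $\zeta$. By \eqref{integral} and a rotation of the contour,
\[
\int_0^\infty\log\abs{D_\zeta(x)}\frac{dx}{x^4}=-\frac\pi3\,\frac{\cos3\vartheta_\zeta}{\abs{\zeta-1}^3}.
\]
This holds for real $\zeta$ by continuity, and both sides then vanish. In particular, the points of $\Rsc$ that are not resonances contribute nothing.

If $\abs{\zeta-1}\le R$, the part of the integral with $x>R$ is $O(R^{-1}\abs{\zeta-1}^{-2})$. If $\abs{\zeta-1}>R$, the part with $x<R$ is $O(R\abs{\zeta-1}^{-4})$. These errors sum to $O(1)$, because $\Rsc$ has cubic growth. Hence
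\begin{equation}\label{carleman}
\sum_{\substack{\zeta\in\calR_g\\0<\abs{\zeta-1}\le R}}\frac{\cos3\vartheta_\zeta}{\abs{\zeta-1}^3}=-\frac3\pi\int_1^R\log\abs{D(x)}\frac{dx}{x^4}+O(1).
\end{equation}
The inequality in the theorem now follows from the first part of Proposition~\ref{D.prop}.

Assume \eqref{Z}. The subharmonic functions $u_t(\nu):=t^{-3}\log\abs{D(t\nu)}$, $t\ge1$, are locally uniformly bounded above and vanish at $0$. They are therefore precompact in $L^1_{\rm loc}(\bbC)$. Suppose that $u_{t_j}\to u$ with $t_j\to\infty$. By \cite[Thm.~3.2.13]{Hormander2}, we have $u(x)\ge\limsup u_{t_j}(x_j)$ whenever $x_j\to x$, and $u_{t_j}\,dx\to u\,dx$ weakly on each real interval.

For $x>0$, take $x_j=\lceil t_jx\rceil/t_j$. The second part of Proposition~\ref{D.prop} then gives $u(x)\ge-V^*x^3/3\pi$. The first part gives the opposite inequality almost everywhere. Since the limit is the same for all subsequences,
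\[
\int_t^{2t}\log\abs{D(x)}\frac{dx}{x^4}=\int_1^2u_t(x)\frac{dx}{x^4}\to-\frac{V^*}{3\pi}\log2.
\]
Summing over dyadic intervals in \eqref{carleman} proves \eqref{weyl}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{count.cor}]
We have
\[
\sum_{0<\abs{\zeta-1}\le R}\abs{\zeta-1}^{-3}=3\int_1^RN_g(t)\frac{dt}{t^4}+O(1),
\]
so the lower bound follows from the inequality in Theorem~\ref{main.thm}.

For the upper bound, let $\beta_j$ and $s_j$ be the eigenvalues and singular values of $B$. The Weyl law for $(P+\lambda_0)^*(P+\lambda_0)$ gives
\[
\#\{s_j\ge t^{-2}\}\sim Wt^3,\qquad W:=(2\pi)^{-3}\vol\{\abs p\le1\}.
\]
By Weyl's inequality $\sum\log^+(a^2\abs{\beta_j})\le\sum\log^+(a^2s_j)$ and Theorem~\ref{model.thm},
\begin{equation}\label{upper}
3\int_1^aN_g(t)\frac{dt}t\le Wa^3+o(a^3).
\end{equation}

Take $K$ to be the $3$-neighborhood of $K_j$, with $\vep=1$ and a curve $\calC$ fixed once and for all. The level sets with $r\ge-2$ have principal curvatures in $[\tanh1,\coth1]$, so the ellipticity constant of $p$ on the collar is universal. Hence
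\[
W\le\frac{\vol(K)}{3\pi^2}+c\area(\del K).
\]
As $j\to\infty$, \eqref{steiner0} bounds the right side by $2W_{K_0}+c(\abs{\chi(\Sigma)}+L)$, with a new universal $c$. An integration by parts converts \eqref{upper} to the stated form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zeta.thm}]
By Patterson--Perry \cite[Thm.~1.9]{PP} and Bunke--Olbrich \cite{BO} (see also \cite[\S2]{GN}), the function $Z$ is a quotient of entire functions of order at most $3$. Apart from finitely many points, its divisor consists of $\Rsc$ together with the points $1-k$, $k\in\bbN$, with multiplicity $-\chi(X)k^2$. Here $\chi(X)=\frac12\chi(\Sigma)<0$. By Lemma~\ref{poincare.lemma}, $1-k\notin\Rsc$ for $k\ge2$. This gives the order of vanishing.

Let
\[
G(\nu):=\prod_{k=1}^\infty\Bigl[\Bigl(1-\frac{\nu^2}{k^2}\Bigr)e^{\nu^2/k^2}\Bigr]^{k^2}.
\]
The functions $Z(1+\nu)Z(1-\nu)$ and $D(\nu)G(\nu)^{\abs{\chi(X)}}$ are even, have order at most $3$, and have the same divisor up to a finite set. Their ratio is therefore a rational function times $e^{a\nu^2}$, for some constant $a$.

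From $G'/G=\pi\nu^2\cot\pi\nu-\nu$ we find that, for $\nu>0$,
\[
\log\abs{G(\nu)}=\nu^2\log\abs{2\sin\pi\nu}-2\int_0^\nu t\log\abs{2\sin\pi t}\>dt-\frac{\nu^2}2.
\]
So the first nonzero Taylor coefficient of $G$ at $k$ has modulus $e^{O(k^2)}$. Since $Z(1+k)\to1$, we conclude that
\[
\log\abs{Z^*(1-k)}=\log\abs{D(k)}+O(k^2),
\]
and the theorem follows from Proposition~\ref{D.prop}.
\end{proof}

\end{document}
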